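\documentclass{amsart}
\usepackage{amssymb}

\newcommand\GR{\mathcal G}
\newcommand\HR{\mathcal H}
\newcommand\NR{\mathcal N}
\newcommand\DD{\mathcal D}
\newcommand\lgg{\mathfrak g}
\newcommand\RR{\mathbb R}
\newcommand\QQ{\mathbb Q}
\newcommand\NN{\mathbb N}
\newcommand\ZZ{\mathbb Z}
\newcommand\supp{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Foliations by surfaces]{The Baum--Connes conjecture for foliations:
The case of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Baum--Connes conjecture, with arbitrary coefficients, for the
monodromy groupoid of every foliation by surfaces, provided that this groupoid
is Hausdorff. Nothing is assumed about curvature, conformal type, codimension,
or compactness. The result also covers Hausdorff holonomy groupoids with planar
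fibers, and laminations; for laminations, it fails when the leaves have
dimension three. The proof rests on a Borel version of the theorem of
Higson--Kasparov and Tu, which we apply to the electrical resistance of the
leaves. As an application, we extend Nistor's isomorphism
$K_*(C_r^*(\GR))\simeq K^*(\lgg^*)$ from families of simply-connected solvable
Lie groups to Lie groupoids with contractible fibers, solvable isotropy
algebras, and orbits of dimension at most two, under the same Hausdorff
condition.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An elliptic family of operators invariant under a Lie groupoid $\GR$ has an
index in $K_0(C_r^*(\GR))$, see \cite{ConnesSurvey,NWX}. To make use of this
index one has to compute the group that contains it. In \cite{Nistor}, Nistor
did so for a family of simply-connected solvable Lie groups with Lie algebra
bundle $\lgg$. His index theorem for gauge-invariant families is built on the
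isomorphism
\begin{equation}\label{eq.thom}
  K_*(C_r^*(\GR))\simeq K^*(\lgg^*).
\end{equation}
The Baum--Connes conjecture predicts \eqref{eq.thom} for every Lie groupoid
with contractible fibers, $\lgg$ being then the Lie algebroid.

The orbits of a family of groups are points. For orbits of dimension one, the
basic result is Connes' Thom isomorphism for flows \cite{ConnesThom}. In
dimension two one meets foliations by surfaces, which are among the examples
for which the conjecture was first formulated \cite{ConnesSurvey}. Their
groupoids need not be amenable.

The known results on such foliations impose a condition on the geometry or on
the dynamics. Baum and Connes proved injectivity of the assembly map for
negatively curved leaves \cite{BC}. Tu \cite{Tu}, extending work of Higson and
Kasparov \cite{HK}, proved the conjecture for groupoids with a continuous,
locally proper function of negative type, and in particular for amenable ones.
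Lafforgue \cite{Lafforgue} proved it for the monodromy groupoids of foliations
of compact manifolds with a leafwise metric of negative curvature. By a theorem
of Candel \cite{Candel}, such a metric exists if all the leaves are conformally
hyperbolic surfaces. However, parabolic and hyperbolic leaves can lie in the
same minimal set, as in the lamination of Kenyon and Ghys \cite{Ghys}. The two
kinds of leaves cannot then be separated by an exact sequence.

In this paper, we prove the conjecture with coefficients for {\em every
foliation by surfaces whose monodromy groupoid is Hausdorff}
(Theorem~\ref{Theorem.planar}). The same theorem applies to a Hausdorff holonomy
groupoid whose fibers are planar, that is, homeomorphic to connected open
subsets of the sphere.

The main new tool is a criterion that requires no continuity in the transverse
direction (Theorem~\ref{Theorem.Borel}). It replaces the continuous, proper
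function in Tu's theorem by a locally bounded {\em Borel} function of negative
type whose balls have uniformly bounded {\em cardinality}. The criterion can be
compared with Renault's theorem that amenability is a Borel property
\cite{Renault}. Its advantage is that the function may be constructed on each
leaf separately. We use the electrical resistance, which is conformally
invariant and is defined in the same way on parabolic and hyperbolic surfaces.
A related result in measured group theory is the treeability of planar Borel
graphs up to null sets \cite{CGMT}; for $K$-theory, null sets cannot be
discarded.

The paper is arranged as follows. Section~\ref{S.Assembly} collects the facts
about assembly maps that we quote. In Section~\ref{S.Borel}, we approximate the
Borel function by continuous functions $f_t$, $t\ge1$, and construct a groupoid
at $t=\infty$ to which Tu's theorem applies. This proves the criterion. In
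Section~\ref{S.Planar}, we verify its hypotheses for planar leaves and obtain
$$
  K_*^{\rm top}(\GR;A)\simeq K_*(A\rtimes\GR)\simeq K_*(A\rtimes_r\GR)
$$
for all $\GR$-algebras $A$. In Section~\ref{S.Thom}, we allow solvable isotropy
and orbits of varying dimension at most two, and prove \eqref{eq.thom} with
coefficients (Theorem~\ref{Theorem.Thom}). This includes the isomorphisms of
Connes and Nistor, and it applies to every Hausdorff Lie groupoid whose fibers
are planes. In the last section, we adapt the counterexamples of Higson,
Lafforgue, and Skandalis \cite{HLS} to show that, for laminations, neither the
dimension nor the planarity hypothesis can be removed.

Two natural cases are not settled here: groupoids that are not Hausdorff, and
smooth foliations with simply-connected leaves of dimension three.

Unless stated otherwise, spaces and groupoids are locally compact, Hausdorff,
and second countable, groupoids have Haar systems, and coefficient algebras are
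separable.

\section{Groupoids and assembly maps\label{S.Assembly}}

We write $s$ and $r$ for the source and range maps of a groupoid $\GR$, and
$\GR_x=s^{-1}(x)$ for its fibers. The full and reduced crossed products are
$A\rtimes\GR$ and $A\rtimes_r\GR$. The first preserves short exact sequences,
and $\GR$ is called {\em exact} if the second does too. A $\GR$-algebra is
{\em proper} if it is a $\GR\ltimes Z$-algebra for a proper $\GR$-space $Z$.

We shall treat two maps at once. By an {\em assembly map} for $\GR$ we mean a
half-exact functor $L_*$ on Le Gall's category $KK^\GR$ \cite{LeGall}, together
with a natural transformation
$$
  \mu_A:L_*(A)\longrightarrow K_*(A\rtimes\GR)
$$
that is bijective when $A$ is proper. We denote by $\mu^r_A$ its composition
with the map to $K_*(A\rtimes_r\GR)$. As usual, half-exactness and homotopy
invariance give six-term exact sequences, compatible with $\mu$. An assembly map
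restricts to the part of $\GR$ over a locally closed invariant set. It also
passes to any equivalent groupoid, since equivalences preserve $KK$-groups,
extensions, proper algebras, and, up to Morita equivalence, crossed products.

The Baum--Connes map of an \'etale groupoid $\Gamma$ is an assembly map in this
sense. Indeed, B\"onicke and Proietti \cite{BP} identify it with the map on the
$K$-theory of crossed products induced by a morphism $P\otimes A\to A$ in
$KK^\Gamma$. Here the tensor product is the maximal one over the unit space,
$P\otimes A$ lies in the localizing subcategory generated by the proper
algebras, and the morphism is invertible for proper $A$. On that subcategory the
two crossed products have the same $K$-theory, so
$K^{\rm top}_*(\Gamma;A)\simeq K_*((P\otimes A)\rtimes\Gamma)$ is half-exact. The
second example will appear in Section~\ref{S.Thom}.

A function $\psi:\GR\to[0,\infty)$ is {\em of negative type} if it vanishes on
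the units, is symmetric (that is, $\psi(g^{-1})=\psi(g)$), and satisfies
$\sum a_ia_j\psi(g_ig_j^{-1})\le0$ whenever the $g_i$ have a common source and
the real numbers $a_i$ have sum zero. We shall use the following two results.

\smallskip
\noindent{\bf Tu's theorem} \cite{Tu}. {\em Let $\HR$ be a groupoid with unit
space $Y$. Assume that $\HR$ is amenable or, more generally, has a continuous
function $\ell$ of negative type such that
$(r,s,\ell):\HR\to Y\times Y\times\RR$ is proper. Then $C_0(Y)$ is a retract in
$KK^\HR$ of a proper $\HR$-algebra.}

\smallskip
\noindent{\bf The amenability criterion} \cite[3.3.7 and 5.3.33]{ADR}. {\em A
groupoid with countable orbits, amenable isotropy groups, and hyperfinite orbit
equivalence relation is amenable.}
\smallskip

\begin{lemma}\label{Lemma.amenable}
Let $Z$ be a $\GR$-space such that $\GR\ltimes Z$ is amenable. Then $\mu_B$ and
$\mu_B^r$ are bijective for every $\GR\ltimes Z$-algebra $B$.
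\end{lemma}

\begin{proof}
Apply Tu's theorem to $\GR\ltimes Z$ and tensor with $B$ over $Z$. This exhibits
$B$ as a retract in $KK^\GR$ of a proper $\GR$-algebra. Both maps are bijective
for proper algebras, and both are natural.
\end{proof}

\section{Borel functions of negative type\label{S.Borel}}

\noindent{\bf Assumption.} {\em In this section, $\Gamma$ is an \'etale groupoid
whose unit space $T$ has finite covering dimension, and $\psi$ is a Borel
function of negative type on $\Gamma$, bounded on compact sets, such that}
\begin{equation}\label{eq.balls}
  N(K):=\sup_{x\in T}\#\{\gamma\in\Gamma_x:\psi(\gamma)\le K\}<\infty
  \quad\text{\em for all }K\ge0.
\end{equation}

We first express these properties by linear inequalities. Let $\Gamma^{[m]}$ be
the space of $m$-tuples $(\gamma_1,\dots,\gamma_m)$ with a common source. On
these spaces, the function $f=\psi$ satisfies the following countable list:
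\begin{align}
  \sum_{i,j}a_ia_jf(\gamma_i\gamma_j^{-1})&\le0
    &&\Big(a_i\in\QQ,\ \sum a_i=0\Big),\label{eq.test1}\\
  f(\gamma_1\gamma_1^{-1})&\le0,\label{eq.test2}\\
  \sum_{i=1}^{2N(K)}f(\gamma_i\gamma_1^{-1})&\ge KN(K)
    &&(K\in\NN,\ \gamma_i\text{ distinct}).\label{eq.test3}
\end{align}
The last inequality holds because at least $N(K)$ of its terms exceed $K$. Since
$\Gamma$ is \'etale, the tuples of distinct elements form a closed subset of
$\Gamma^{[m]}$. Fix a continuous symmetric function $\omega\ge\psi$. The next
lemma is a version of Day's convexity argument.

\begin{lemma}\label{Lemma.approx}
Let $C\subset\Gamma$ be compact and let $\epsilon>0$. Given finitely many
inequalities from the list, there is a continuous symmetric function $f$, with
$0\le f\le\omega$, that satisfies them up to $\epsilon$ whenever all the
$\gamma_i$ lie in $C$.
\end{lemma}

\begin{proof}
Let $Q$ be the disjoint union of the compact sets of tuples involved. The
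inequalities take the form $\Phi(f)\le0$ on $Q$, with $\Phi$ affine. The
continuous symmetric functions between $0$ and $\omega$ form a convex set
$\mathcal C$. If the lemma fails, then $\Phi(\mathcal C)$ misses the open convex
set $\{h<\epsilon\}$ of $C(Q,\RR)$. The Hahn--Banach theorem then gives a
probability measure $\nu$ on $Q$ with $\int\Phi(f)\,d\nu\ge\epsilon$ for all
$f\in\mathcal C$.

Let $\nu'$ be the sum of the images of $\nu$ under the maps
$\gamma_i\gamma_j^{-1}$. It is finite, symmetric, and compactly supported.
Approximating $\psi$ by continuous functions, and then truncating and
symmetrizing, we see that $\psi$ lies in the closure of $\mathcal C$ in
$L^1(\nu')$. Hence $\int\Phi(\psi)\,d\nu\ge\epsilon$, which contradicts
$\Phi(\psi)\le0$.
\end{proof}

The lemma gives no control outside $C$. We shall make the uncontrolled region
invisible by adding a slowly growing proper function. Choose compact symmetric
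sets $C_n$ exhausting $\Gamma$, with $C_n\cup C_nC_n$ in the interior of
$C_{n+1}$. Let $\lambda=\sum_{n\ge1}\lambda_n$, where
$\lambda_n:\Gamma\to[0,1]$ is continuous, symmetric, zero on $C_n$, and one
outside $C_{n+1}$. Then $\lambda\le n-1$ on $C_n$ and $\lambda\ge n-1$ outside
$C_n$. So $\lambda$ is continuous and proper, and
\begin{equation}\label{eq.ultra}
  \lambda(\gamma\gamma')\le\max\{\lambda(\gamma),\lambda(\gamma')\}+2.
\end{equation}

Enumerate our list of inequalities. Let $f_n$ be given by
Lemma~\ref{Lemma.approx} for the first $n$ of them, with
$C=\{\lambda\le(n+1)^2\}$ and $\epsilon=1/n$. Define $f_t$ for $t\ge1$ by linear
interpolation. Each inequality is then satisfied by $f_t$ on
$\{\lambda\le t^2\}$, with an error that tends to zero as $t\to\infty$.

Let $\Lambda=\Gamma\times[1,\infty)$, an \'etale groupoid over
$T\times[1,\infty)$. For $K\in\NN$, put
\begin{gather*}
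  \ell(\gamma,t)=f_t(\gamma)+\lambda(\gamma)/t,\\
  E_K=\{(\gamma,t):\ \ell(\gamma,t)\le K,\ \lambda(s(\gamma))\le K,\
  \lambda(r(\gamma))\le K\}.
\end{gather*}
The set $E_K$ is closed, symmetric, and contained in the interior of $E_{K+1}$.
On $E_K$ we have $\lambda(\gamma)\le Kt$, so $E_K\cap\{t\le n\}$ is compact.
Since $\ell\le\omega+\lambda$, the set $C\times[1,\infty)$ lies in some $E_K$
whenever $C\subset\Gamma$ is compact.

\begin{lemma}\label{Lemma.control}
Fix $K$.
\begin{enumerate}
\item[(i)] $E_KE_K\subset E_{K'}$ for some $K'$.
\item[(ii)] The fibers of $s$ and $r$ on $E_K$ have bounded cardinality.
\item[(iii)] Let $t_n\to\infty$ and
$(\gamma^n_1,\dots,\gamma^n_m)\in\Gamma^{[m]}$, with $(\gamma_i^n,t_n)\in E_K$.
If $\ell(\gamma_i^n(\gamma_j^n)^{-1},t_n)\to\ell_{ij}$, then $\ell_{ii}=0$, and
$\sum a_ia_j\ell_{ij}\le0$ whenever $\sum a_i=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
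By compactness, it suffices to prove (i) and (ii) for large $t$. Our approximate
inequalities then apply to elements of $E_K$, because $Kt\le t^2$. Let
$(\gamma,t),(\gamma',t)\in E_K$ with $\gamma,\gamma'\in\Gamma_x$. Apply
\eqref{eq.test1} to $(\gamma,\gamma',x)$ with coefficients $(1,1,-2)$. For large
$t$, we obtain
\begin{equation}\label{eq.product}
  f_t(\gamma\gamma'^{-1})\le2f_t(\gamma)+2f_t(\gamma')+1\le4K+1.
\end{equation}
Together with \eqref{eq.ultra}, this proves (i).

Let $L=8K+4$. If, for large $t$, a fiber of $s$ on $E_K$ had $2N(L)$ distinct
elements, then \eqref{eq.test3} and \eqref{eq.product} would give
$LN(L)-1\le(8K+2)N(L)$. This is false, since $N(L)\ge1$. By symmetry, (ii)
follows.

For (iii), pass to a subsequence along which the contributions of $f_t$ and of
$\lambda/t$ converge separately. The first limit has the required properties by
\eqref{eq.test1} and \eqref{eq.test2}. The second, $(u_{ij})$, is symmetric,
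vanishes on the diagonal, and satisfies $u_{ik}\le\max\{u_{ij},u_{jk}\}$ by
\eqref{eq.ultra}. Thus $u_{ij}\le\tau$ is an equivalence relation for each
$\tau\ge0$. Summing over its classes $I$, we get
$$
  \sum_{i,j}a_ia_ju_{ij}
  =-\int_0^\infty\sum_I\Big(\sum_{i\in I}a_i\Big)^2d\tau\le0.
$$
\end{proof}

Recall that a {\em bisection} is a subset on which $s$ and $r$ are injective. In
an \'etale groupoid, every compact bisection is contained in an open one.

\begin{lemma}\label{Lemma.bisections}
Each $E_K$ is covered by finitely many open bisections of $\Lambda$.
\end{lemma}

\begin{proof}
Let $d=\dim\Lambda$, let $b$ be the bound in Lemma~\ref{Lemma.control}(ii), and
put $m=2b(d+1)+1$. Call two distinct elements of $E_K$ {\em adjacent} if they
have the same source or the same range. Write a compact set $E\subset E_K$ as a
finite union of compact bisections $A_k$. We show by induction that
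$A_1\cup\dots\cup A_k$ is a union of $m$ compact bisections $B_j$, with each
point in at most $d+1$ of them.

Assume this for $k-1$. The points of $A_k$ that are adjacent to no point of
$B_j$ form an open subset $O_j$ of $A_k$. The $O_j$ cover $A_k$, since each point
has fewer than $2b$ adjacent points and each of these lies in at most $d+1$ of
the $B_j$. Shrink $(O_j)$ to a closed cover $(F_j)$ of $A_k$. Then $B_j\cup F_j$
is a compact bisection. Enlarge these sets to open bisections. By the dimension
bound, the resulting cover of $A_1\cup\dots\cup A_k$ has a closed shrinking of
multiplicity at most $d+1$. This completes the induction.

Hence $E_K\cap\{n\le t\le n+1\}$ is covered by $m$ open bisections, which we may
take inside $\{n-1/3<t<n+4/3\}$. Taking unions over even $n$ and over odd $n$
gives $2m$ open bisections that cover $E_K$.
\end{proof}

We now attach a boundary to $\Lambda$. The construction is modeled on the coarse
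groupoid of Skandalis, Tu, and Yu \cite{STY}, with the $E_K$ as controlled sets.

\begin{lemma}\label{Lemma.boundary}
There is a $\Gamma$-space $W$, with proper anchor map $p:W\to T$, that contains
$T\times[1,\infty)$ as an open invariant subset and has the following property.
If $Y$ is the complement of this subset, then $\Gamma\ltimes Y$ is an open
subgroupoid of an \'etale groupoid $\HR$ over $Y$ that satisfies the hypothesis
of Tu's theorem.
\end{lemma}

\begin{proof}
Let $\DD$ be the algebra, under the pointwise product, of bounded continuous real
functions on $\Lambda$ that are supported in some $E_K$. By
Lemma~\ref{Lemma.control}, $\DD$ is stable under inversion, under the convolution
$u*v$, under the restriction $u\mapsto u^0$ to the units, and under
$u\mapsto s_*u$. Here $s_*u$ is the function on the units obtained by summing $u$
over the fibers of $s$.

Lemma~\ref{Lemma.bisections} and a partition of unity give, for each $K$,
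finitely many elements of $\DD$, each supported in a bisection, whose sum $e_K$
equals one on $E_K$. Let $\DD_0$ be a countable $\QQ$-subalgebra of $\DD$, stable
under the above operations, that contains these functions, the functions
$e_K\ell$ and $e_K/t$, and a dense subset of $C_c(\Lambda,\RR)$. We also include
the functions $\tilde f(\gamma,t)=f(\gamma)$, where $f$ runs through a countable
subset of $C_c(\Gamma,\RR)$ with dense span whose members are supported in
bisections.

Let $\overline\Lambda$ be the spectrum of the commutative $C^*$-algebra generated
by $\DD_0$. It is second countable and contains $\Lambda$ as a dense open subset.
The closures $\overline E_K$ are compact, and their interiors cover
$\overline\Lambda$. The functions $\ell$ and $1/t$ extend continuously, and
$\Lambda=\{1/t\ne0\}$. Let $W$ be the closure of $T\times[1,\infty)$.

We extend the groupoid operations by continuity. A sequence in a fixed $E_K$
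converges in $\overline\Lambda$ exactly when every $w\in\DD_0$ converges along
it. In particular, inversion extends. The sets $\{u\ne0\}$, with $u\in\DD_0$
supported in a bisection, cover $\overline\Lambda$. For two such functions $u$
and $v$, we have on $\Lambda$
\begin{gather*}
  w(s(g))=\frac{(u*w^0)(g)}{u(g)},\qquad
  w(\sigma_u(x))=\frac{s_*(uw)(x)}{s_*u(x)},\\
  w(gh)=\frac{s_*\big((u*v)w\big)(s(h))}{u(g)v(h)},
\end{gather*}
wherever the denominators are nonzero. Here $\sigma_u$ is the inverse of
$s:\{u\ne0\}\to\{s_*u\ne0\}$. The first formula extends $s$, and hence $r$, to
$\overline\Lambda$. The second shows that the extended $s$ still maps $\{u\ne0\}$
homeomorphically onto the open subset $\{s_*u\ne0\}$ of $W$. Consequently, the
composable pairs of $\Lambda$ are dense among those of $\overline\Lambda$. The
third formula then extends the product. The groupoid axioms hold by density, so
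$\overline\Lambda$ is an \'etale groupoid over $W$.

Let $\HR=\{1/t=0\}$ be its restriction to $Y$. Finitely many arrows of $\HR$ with
a common source are limits of arrows with a common source in some $E_K$. So $\ell$
is of negative type on $\HR$, by Lemma~\ref{Lemma.control}(iii).

The map $f\mapsto\tilde f$ embeds $C_0(\Gamma)$ in $C_0(\overline\Lambda)$ and
$C_0(T)$ in $C_0(W)$. The latter embedding is nondegenerate, because the units in
$E_K$ project into a compact subset of $T$. It therefore defines a proper map
$p:W\to T$. An arrow of $\HR$ at which $\ell$, $\lambda\circ p\circ s$, and
$\lambda\circ p\circ r$ are all less than $K$ belongs to $\overline E_K$. Hence
$(r,s,\ell)$ is proper on $\HR$.

Finally, let $O\subset\overline\Lambda$ be the union of the open sets
$\{\tilde f\ne0\}$. It consists of the limits of those convergent sequences
$(\gamma_n,t_n)$ for which $\gamma_n$ converges in $\Gamma$. Thus $O$ is a
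subgroupoid, and the projection extends to a continuous homomorphism
$q:O\to\Gamma$. For each $f$ in our countable set, $s$ maps $\{\tilde f\ne0\}$
homeomorphically onto $\{s_*\tilde f\ne0\}=p^{-1}(s\{f\ne0\})$. So
$(q,s):O\to\Gamma\times_TW$ is a homeomorphism. This defines an action of $\Gamma$
on $W$ with $O=\Gamma\ltimes W$.
\end{proof}

\begin{theorem}\label{Theorem.Borel}
Let $\Gamma$ satisfy the Assumption. Let $\GR$ be a groupoid over $T$ with a
continuous homomorphism $\pi:\GR\to\Gamma$ that is the identity on $T$, such that
the groups $\pi^{-1}(x)$, $x\in T$, are amenable. Then, for every assembly map of
$\GR$ and every $\GR$-algebra $A$, the map $\mu_A$ is bijective. If $\GR$ is exact,
then $\mu^r_A$ is also bijective.

In particular, if $\Gamma$ is exact, then it satisfies the Baum--Connes conjecture
with coefficients.
\end{theorem}

\begin{proof}
Let $W$, $Y$, and $\HR$ be as in Lemma~\ref{Lemma.boundary}. The groupoid $\GR$
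acts on $W$ through $\pi$. Let $A_W$ and $A_Y$ be the pull-backs of $A$ to $W$ and
$Y$, regarded as $\GR$-algebras.

By Tu's theorem, $C_0(Y)$ is a retract in $KK^\HR$ of an $\HR\ltimes Z$-algebra
$\mathcal A$, where $Z$ is a proper $\HR$-space. Pull this back along
$\GR\ltimes Y\to\Gamma\ltimes Y\subset\HR$ and tensor with $A_Y$. We find that
$A_Y$ is a retract in $KK^\GR$ of the $\GR\ltimes Z$-algebra
$A_Y\otimes_Y\mathcal A$.

The groupoid $\GR\ltimes Z$ has countable orbits. Each of its isotropy groups
contains a group $\pi^{-1}(x)$ with finite index. Its orbit relation is contained
in that of the proper \'etale groupoid $\HR\ltimes Z$, so it has a Borel
transversal and is hyperfinite. Thus $\GR\ltimes Z$ is amenable. By
Lemma~\ref{Lemma.amenable}, $\mu$ and $\mu^r$ are bijective for $A_Y$.

In the exact sequence of $\GR$-algebras
$$
  0\to A\otimes C_0[1,\infty)\to A_W\to A_Y\to0,
$$
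the ideal is equivariantly contractible. Therefore $\mu$ is bijective for $A_W$,
and so is $\mu^r$ if $\GR$ is exact. Since $p$ is proper, there is an equivariant
homomorphism $A\to A_W$, and evaluation at $t=1$ is a left inverse for it. Hence
$A$ is a retract of $A_W$, and the theorem follows.
\end{proof}

\section{The case of planar leaves\label{S.Planar}}

Let $M$ be a manifold foliated by surfaces or, more generally, a lamination by
smooth surfaces with finite-dimensional transversals. Let $\GR$ be its monodromy
groupoid or its holonomy groupoid. Then $r:\GR_x\to M$ is the universal cover,
respectively the holonomy cover, of the leaf through $x$.

\smallskip
\noindent{\bf Assumption.} {\em In this section, $\GR$ is Hausdorff and its fibers
are planar.}
\smallskip

For the monodromy groupoid, the second condition is automatic.

Choose a leafwise Riemannian metric for which some proper function on $M$ has
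leafwise gradient of length at most one, and lift it to the fibers. The fibers are
then complete, and right translations are isometries. The arrows with source in a
compact set and within a fixed distance of their source form a compact set.

Cover $M$ by a locally finite sequence of flow boxes $\{|z|<1\}\times T_i$, each
relatively compact in a larger box. Let $T$ be the disjoint union of the $T_i$,
mapped to $M$ by $y\mapsto(0,y)$. The pull-back $\Gamma$ of $\GR$ to $T$ is an
\'etale groupoid equivalent to $\GR$. For $x\in T$, let $X_x$ be the fiber of $\GR$
at the image of $x$. Each $\gamma\in\Gamma_x$ determines a point of $X_x$. If
$r(\gamma)=y\in T_i$, let
$$
  B_\gamma\subset P_\gamma\subset X_x
$$
be the lifts through this point of the discs $\{|z|\le\delta_i\}\times\{y\}$ and
$\{|z|\le1/2\}\times\{y\}$. For fixed $x$ and $i$, the discs $P_\gamma$ are
pairwise disjoint.

We choose $\delta_i$ as follows. A plane annulus of sufficiently large modulus
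contains an essential round annulus whose radii have ratio two
\cite[Theorem~2.1]{McMullen}. The leafwise metric has bounded dilatation in each
box. So we can take $\delta_i$ small enough that all the annuli between $B_\gamma$
and $\partial P_\gamma$ have a modulus this large.

For $f\in H^1_{\rm loc}(X_x)$, let $\langle f\rangle_\gamma$ be the mean of $f$
over $B_\gamma$ with respect to Lebesgue measure in the coordinate $z$. Define the
{\em resistance} between $\gamma,\gamma'\in\Gamma_x$ by
$$
  \rho(\gamma,\gamma')=\sup\Big\{|\langle f\rangle_\gamma
  -\langle f\rangle_{\gamma'}|^2:\ \int_{X_x}|df|^2\le1\Big\}.
$$
No condition is imposed on $f$ at infinity. By right invariance,
$\rho(\gamma,\gamma')=\psi_0(\gamma\gamma'^{-1})$, where
$\psi_0(\gamma)=\rho(\gamma,s(\gamma))$.

\begin{lemma}\label{Lemma.resistance}
The function $\psi_0$ is finite, upper semicontinuous, and of negative type. In
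particular, it is Borel and bounded on compact sets.
\end{lemma}

\begin{proof}
Fix $\gamma\in\Gamma_x$. Let $\Omega\subset X_x$ be a compact connected subsurface
with smooth boundary that contains $B_\gamma$ and $B_x$ in its interior. Define
$\rho_\Omega$ in the same way as $\psi_0(\gamma)$, using functions on $\Omega$. Then
$\psi_0(\gamma)\le\rho_\Omega$, and $\rho_\Omega<\infty$ by the Poincar\'e inequality
on $\Omega$.

Let $\Omega_n$ exhaust $X_x$. Choose extremal functions $h_n$ for $\rho_{\Omega_n}$,
with $\langle h_n\rangle_x=0$. They are bounded in $H^1(\Omega_k)$ for each $k$. A
weak limit in $H^1_{\rm loc}$ has energy at most one, and the means converge. Hence
$\psi_0(\gamma)=\inf_\Omega\rho_\Omega$.

Now let $\gamma_n\to\gamma$ and $x_n=s(\gamma_n)$. Because $\GR$ is Hausdorff, the
map $s$ is a product near the compact set $\Omega$. So for large $n$ there are
embeddings $\Omega\to X_{x_n}$ converging to the inclusion. The pulled-back metrics
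converge uniformly, and the densities defining the two means converge in
$L^2(\Omega)$. Pulling back functions and using the Poincar\'e inequality again, we
obtain $\limsup\psi_0(\gamma_n)\le\rho_\Omega$. This proves upper semicontinuity.

Finally, $b_\gamma(f)=\langle f\rangle_\gamma-\langle f\rangle_x$ is a bounded
functional on the Hilbert space of functions of finite energy modulo constants.
Since $\rho(\gamma,\gamma')=\|b_\gamma-b_{\gamma'}\|^2$, the function $\psi_0$ is of
negative type.
\end{proof}

A bound on the resistance does not bound the distance. For example, the resistance
between the two central unit discs in the double of a hyperbolic disc stays bounded
as the radius grows. It does bound the number of points, and this is the reason for
the form of \eqref{eq.balls}. The next lemma is a conformal version of an estimate
of Jonasson and Schramm for planar graphs \cite{JS}, with uniformization in place of
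circle packing.

\begin{lemma}\label{Lemma.packing}
Among any $n\ge2$ distinct elements of $\Gamma_x$ with ranges in the same $T_i$,
there are two with resistance at least $(4\pi)^{-1}\log(4n/9)$.
\end{lemma}

\begin{proof}
By Koebe's uniformization theorem for planar surfaces, $X_x$ is conformally a domain
in the Riemann sphere. We may assume that $\infty$ lies outside the $n$ disjoint
discs $P_{\gamma_j}$. By the choice of $\delta_i$, there are $z_j$ and $r_j$ such
that
$$
  B_{\gamma_j}\subset\{|z-z_j|\le r_j\},\qquad
  \{|z-z_j|<2r_j\}\subset P_{\gamma_j}.
$$
Assume that $r_1$ is the smallest radius, and let $R=|z_k-z_1|$ be the largest of
the distances $|z_j-z_1|$. Disjointness gives $R\ge2r_1+2r_k\ge4r_1$. Comparing
areas,
$$
  4nr_1^2\le(R+2r_1)^2\le9R^2/4.
$$
Thus $L:=\log(R/2r_1)\ge\frac12\log(4n/9)$, and $L>0$. On $B_{\gamma_k}$ we have
$|z-z_1|\ge R-r_k\ge R/2$.

Let $f$ be the function $\log(|z-z_1|/r_1)$, truncated to $[0,L]$. It vanishes on
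$B_{\gamma_1}$ and equals $L$ on $B_{\gamma_k}$. By conformal invariance, its energy
on $X_x$ is at most $2\pi L$. Hence $\rho(\gamma_1,\gamma_k)\ge L/2\pi$.
\end{proof}

Elements of $\Gamma_x$ with $\psi_0\le K$ have pairwise resistance at most $4K$. So
at most $3e^{16\pi K}$ of them have range in a given $T_i$. Write $i(y)=i$ for
$y\in T_i$, and put
\begin{equation}\label{eq.psi}
  \psi(\gamma)=\psi_0(\gamma)+\big(i(r(\gamma))-i(s(\gamma))\big)^2.
\end{equation}
Then $\Gamma$ and $\psi$ satisfy the Assumption of Section~\ref{S.Borel}, with
$N(K)\le3(2\sqrt K+1)e^{16\pi K}$.

It remains to prove exactness. We use the method of operator norm localization
\cite{CTWY} and the following theorem of Fujiwara and Papasoglu
\cite[Theorem~1.1]{FP}. For each $m>0$ there is a constant $D(m)$ such that every
geodesic space with a continuous injection into $\RR^2$ has a cover by sets of
diameter at most $D(m)$, with each ball of radius $m$ meeting at most four of them.
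For use in the next section, we allow an extension of $\Gamma$ by solvable groups.

\begin{lemma}\label{Lemma.exact}
Let $\pi:\GR'\to\Gamma$ be either the identity of $\Gamma$, or a surjective
submersive homomorphism of Lie groupoids over $T$ whose kernel is a family of
solvable groups. Then $\GR'$ is exact.
\end{lemma}

\begin{proof}
Let $A$ be a $\GR'$-algebra, and let $\operatorname{Reg}_x$ be the regular
representation on $L^2(\GR'_x)\otimes A_x$. Bounded functions on $\Gamma_x$ act on
this module by multiplication, through $\pi$. Let $a$ be a compactly supported
element of the convolution algebra, with $\pi(\supp a)$ in a compact symmetric set
$C\subset\Gamma$. We write $\|a\|_I$ for the usual $L^1$-type norm. For
$\chi\in C_c(\Gamma)$ with $0\le\chi\le1$, put
$n_\chi(a,y)=\|\chi\operatorname{Reg}_y(a)\chi\|$. We first show that for each
$\epsilon>0$ there is such a $\chi$, depending only on $C$ and $\epsilon$, with
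\begin{equation}\label{eq.local}
  \|a\|_r\le\sup_yn_\chi(a,y)+\epsilon\|a\|_I.
\end{equation}

Give $\Gamma_x$ the pseudometric $d$ induced by $X_x$. There is a constant $R$ with
$d(\gamma,\gamma')\le R$ whenever $\gamma\gamma'^{-1}\in C$. By \cite{FP},
$\Gamma_x$ has a cover $(V_\alpha)$ by sets of diameter at most $D(m+1)$, with each
$m$-ball meeting at most four of them. (If $X_x$ is a sphere, first remove a small
open disc that misses $\Gamma_x$; this changes distances by at most one.) Divide the
functions $\max\{0,1-d(\cdot,V_\alpha)/m\}$ by the square root of the sum of their
squares. The resulting functions $\xi_\alpha$ have supports of diameter at most
$D'=D(m+1)+2m$ and satisfy
$$
  \sum_\alpha\xi_\alpha^2=1,\qquad
  0\le1-\sum_\alpha\xi_\alpha(\gamma)\xi_\alpha(\gamma')
  \le18\,d(\gamma,\gamma')^2/m^2.
$$
Take $m$ with $18R^2/m^2\le\epsilon$. By the Schur test,
$\operatorname{Reg}_x(a)$ is within $\epsilon\|a\|_I$ of
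$\sum\xi_\alpha\operatorname{Reg}_x(a)\xi_\alpha$. The norm of this sum is at most
the supremum of the norms of the compressions of $\operatorname{Reg}_x(a)$ to the
sets $S_\alpha=\{\gamma\in\supp\xi_\alpha:r(\gamma)\in s(C)\}$. Right translation by
the inverse of an element of $S_\alpha$ carries $S_\alpha$ into the compact set
$$
  \{\gamma\in\Gamma:\ r(\gamma),s(\gamma)\in s(C),\ d(\gamma,s(\gamma))\le D'\}.
$$
Any $\chi$ equal to one on this set gives \eqref{eq.local}.

The kernel $\NR$ of $\pi$ is a family of amenable groups, so $A\rtimes\NR$ is a
$C_0(T)$-algebra with fibers $A_y\rtimes\NR_y=A_y\rtimes_r\NR_y$. For $y$ near a
given point, $\supp\chi\cap\Gamma_y$ lies in finitely many disjoint bisections, which
lift to local sections of $\GR'$. These lifts identify
$\chi\operatorname{Reg}_y(a)\chi$ with the value at $y$ of a fixed finite matrix over
$A\rtimes\NR$. Hence $n_\chi(a,\cdot)$ is upper semicontinuous. It vanishes outside
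the compact set $s(\supp\chi)$.

Now let $J\subset A$ be an invariant ideal, and let $\bar a$ be the image of $a$
modulo $J$. Choose an increasing, commuting approximate unit $(u_k)$ of $J$. Since
each $\NR_y$ is amenable, $n_\chi((1-u_k)a,y)$ decreases to
$n_\chi(\bar a,y)\le\|\bar a\|_r$. By Dini's argument for upper semicontinuous
functions, the suprema over $y$ also have a limit at most $\|\bar a\|_r$. So
\eqref{eq.local} gives
$$
  \operatorname{dist}(a,J\rtimes_r\GR')\le\limsup_k\|(1-u_k)a\|_r
  \le\|\bar a\|_r+\epsilon\|a\|_I.
$$
Since $\epsilon$ is arbitrary, $\GR'$ is exact.
\end{proof}

\begin{theorem}\label{Theorem.planar}
Let $M$ be a manifold foliated by surfaces, or a lamination by smooth surfaces with
finite-dimensional transversals. Let $\GR$ be its monodromy groupoid or, if all
holonomy covers are planar, its holonomy groupoid. Assume that $\GR$ is Hausdorff.
Then, for every $\GR$-algebra $A$, the Baum--Connes map and the regular
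representation give isomorphisms
$$
  K^{\rm top}_*(\GR;A)\simeq K_*(A\rtimes\GR)\simeq K_*(A\rtimes_r\GR).
$$
\end{theorem}

\begin{proof}
The statement is invariant under equivalence of groupoids, so we may replace $\GR$ by
$\Gamma$. Apply Theorem~\ref{Theorem.Borel}, using the function \eqref{eq.psi} and
Lemma~\ref{Lemma.exact}.
\end{proof}

\section{The Connes--Thom isomorphism: Solvable isotropy\label{S.Thom}}

Let now $\GR$ be a Hausdorff Lie groupoid over $M$ with contractible fibers, and let
$\lgg\to M$ be its Lie algebroid. Let $P$ be the algebra of continuous functions
vanishing at infinity on the cotangent bundle along the fibers of $r$. The Dolbeault
operators of the almost complex manifolds $T^*(r^{-1}(x))$, formed with an invariant
metric, define Kasparov's Dirac class $D\in KK^\GR(P,C_0(M))$. The crossed product
$(P\otimes_MA)\rtimes\GR$ is Morita equivalent to $C_0(\lgg^*)\otimes_MA$. Hence $D$
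induces the {\em Connes--Thom map}
\begin{equation}\label{eq.CT}
  \mu_A:K_*(C_0(\lgg^*)\otimes_MA)\longrightarrow K_*(A\rtimes\GR).
\end{equation}
For $A=C_0(M)$, it sends the symbol class of an invariant elliptic family on the
fibers to the index of that family.

\begin{lemma}\label{Lemma.CT}
The map \eqref{eq.CT} is an assembly map in the sense of Section~\ref{S.Assembly}.
\end{lemma}

\begin{proof}
Naturality and half-exactness are immediate from the construction. Let $A$ be an
algebra over a proper $\GR$-space $Z$. The stabilizers are compact Lie groups, and they
act freely on fibers of $\GR$. A group of prime order cannot act freely on a
contractible manifold. So the stabilizers are trivial.

The usual slice argument applies at each $z_0\in Z$. Extend a local coordinate system
on the orbit of $z_0$ to a continuous map $Z\to\RR^k$. Convolve it with a smooth bump
function on $\GR$ concentrated near the units. The resulting map $h$ is continuously
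differentiable along the orbits, with invertible derivative at $z_0$. Let $S$ be a small
neighborhood of $z_0$ in $\{h=h(z_0)\}$. By the implicit function theorem, the map
$\GR\times_MS\to Z$ is a local homeomorphism. It is injective for small $S$, because the
action is free and proper.

Both sides of \eqref{eq.CT} are continuous under increasing unions of ideals. By this
and the five lemma, we may assume that $Z=\GR\times_MS$, where $S$ lies over a compact
set $M_0\subset M$. Then $\GR\ltimes Z$ is equivalent to the space $S$, and $\mu_A$
becomes the map $K_*(P\otimes_MA|_S)\to K_*(A|_S)$ induced by $D$.

For a contractible manifold $X$, the index map identifies $K^*(T^*X)$ with $\ZZ$, by
Poincar\'e duality. By the universal coefficient theorem, $D$ is therefore a
$KK$-equivalence on each fiber. A fiberwise $KK$-equivalence of separable nuclear
continuous fields over a finite-dimensional compact metrizable space is invertible over
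that space \cite{Dadarlat}. So $D$ is invertible over $M_0$, and $\mu_A$ is bijective.
\end{proof}

\begin{theorem}\label{Theorem.Thom}
Let $\GR$ be a Hausdorff Lie groupoid over $M$ with contractible fibers, solvable
isotropy Lie algebras, and orbits of dimension at most two. Let $U\subset M$ be the open
set foliated by the two-dimensional orbits, and assume that the monodromy groupoid of this
foliation is Hausdorff. Then, for every $\GR$-algebra $A$, the Connes--Thom map gives
isomorphisms
$$
  K_*(C_0(\lgg^*)\otimes_MA)\simeq K_*(A\rtimes\GR)\simeq K_*(A\rtimes_r\GR).
$$
\end{theorem}

\begin{proof}
The fibers of $\GR$ are simply-connected. So the anchor integrates to a surjective
submersive homomorphism from $\GR|_U$ onto the monodromy groupoid. Its kernel consists of
the identity components of the isotropy groups, which are solvable. Pull this homomorphism
back to the transversal $T$ of Section~\ref{S.Planar}. Then Theorem~\ref{Theorem.Borel},
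the function \eqref{eq.psi}, and Lemmas~\ref{Lemma.exact} and \ref{Lemma.CT} show that
$\mu$ and $\mu^r$ are bijective for $A|_U$.

Let $F_j$ be the union of the orbits of dimension $j$, for $j=0,1$. The sets $F_0$ and
$F=F_0\cup F_1$ are closed. The groupoid $\GR|_{F_0}$ is a family of solvable groups, and
hence is amenable. Near each point of $F_1$, choose a hypersurface transverse to a vector
field in the image of the anchor. The pull-back of $\GR|_{F_1}$ to countably many such
hypersurfaces, meeting all orbits in $F_1$, is an equivalent groupoid with countable
orbits. Its orbit relation is induced by a lamination by curves, so it is hyperfinite. Its
isotropy groups have solvable identity components, and their component groups are cyclic,
being quotients of the fundamental groups of the orbits. Thus $\GR|_{F_1}$ is amenable.

Lemma~\ref{Lemma.amenable} now applies to $A|_{F_0}$ and $A|_{F_1}$. The full and reduced
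crossed products agree for these two algebras, and therefore also for $A|_F$. Consequently,
the sequences
$$
  0\to A|_{F_1}\to A|_F\to A|_{F_0}\to0,\qquad
  0\to A|_U\to A\to A|_F\to0
$$
remain exact under both crossed products. Two applications of the five lemma finish the
proof.
\end{proof}

When all orbits are points, we recover the isomorphism \eqref{eq.thom} of \cite{Nistor}.
When the fibers are planes, the other hypotheses hold automatically.

\begin{corollary}\label{Cor.planes}
Let $\GR$ be a Hausdorff Lie groupoid whose fibers are diffeomorphic to $\RR^2$. Then the
index map $K^*(\lgg^*)\to K_*(C_r^*(\GR))$ is an isomorphism.
\end{corollary}

\begin{proof}
Lie algebras of dimension at most two are solvable. Over $U$ the anchor is injective, so
$\GR|_U$ is itself the monodromy groupoid.
\end{proof}

{\em Observation.} In the situation of Theorem~\ref{Theorem.Thom}, with $M$ compact, the
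index of an invariant elliptic family on the fibers vanishes exactly when its symbol class
in $K^0(\lgg^*)$ does. Every nonzero symbol class, including a torsion class, therefore
obstructs the existence of an invertible perturbation by regularizing operators.

\section{Three-dimensional leaves and leaves of positive genus\label{S.Examples}}

We close by showing that the hypotheses on the leaves in Theorem~\ref{Theorem.planar} are
needed. The $K$-theoretic argument is that of \cite{HLS}, applied to a principal groupoid of
the kind considered in \cite{AF}. Our only contribution is the choice of the leaves.

\begin{theorem}\label{Theorem.examples}
The reduced Baum--Connes map, with trivial coefficients, fails to be surjective for
\begin{enumerate}
\item[(i)] the holonomy groupoid of a compact lamination whose leaves are planes and closed
surfaces;
\item[(ii)] the monodromy groupoid of a non-compact lamination all of whose leaves are
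diffeomorphic to $\RR^3$.
\end{enumerate}
In both cases the groupoid is Hausdorff and the transversals have dimension zero.
\end{theorem}

\begin{proof}
Let $V$ be a closed orientable arithmetic hyperbolic surface in case (i), and the interior of
a handlebody of genus two in case (ii). Let $G=\pi_1(V)$. Congruence subgroups provide a
decreasing sequence of normal subgroups $G_n$ of finite index, with trivial intersection, such
that the Cayley graphs of the $G/G_n$ are expanders. Let $\widehat G=\varprojlim G/G_n$. Let
$$
  S=\widehat G\sqcup\bigsqcup_nG/G_n
$$
be the compact space of vertices and ends of the coset tree. The leaves of the lamination
$(\widetilde V\times S)/G$ are copies of $\widetilde V$ and the finite covers
$V_n=\widetilde V/G_n$. Each $V_n$ is open and closed. This is the lamination in (i).

In case (ii), $\widetilde V\simeq\RR^3$, and each $V_n$ is an open handlebody. Embed $V_n$ as
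an open subset of a copy of $\RR^3$, and attach this copy to the lamination along $V_n$. The
result is a Hausdorff lamination all of whose leaves are $\RR^3$.

In both cases the groupoid is principal, and hence Hausdorff. Its restriction $\Gamma$ to the
complete transversal $S$ is the union of $G\ltimes\widehat G$ and the pair groupoids of the sets
$G/G_n$. The Laplacian of a finite generating set of $G$ defines an element of $C_c(\Gamma)$. Its
regular representations are the Laplacians on $\ell^2(G/G_n)$ and on $\ell^2(G)$. So zero is
isolated in its spectrum. The spectral projection $e\in C_r^*(\Gamma)$ has rank one on each
$\ell^2(G/G_n)$ and vanishes over $\widehat G$.

Suppose that $[e]$ is the image of a class $c\in K_0(C^*(\Gamma))$. The group $G$ is a-T-menable,
so $K_0(C(\widehat G)\rtimes G)\simeq K_0(C(\widehat G)\rtimes_rG)$ by \cite{HK}. Hence the
restriction of $c$ to $\widehat G$ is zero. It follows that $c$ comes from the ideal
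$\bigoplus_n\operatorname{End}\ell^2(G/G_n)$, and so has rank zero for large $n$. This contradicts
the rank of $e$. Since the Baum--Connes map factors through $K_0(C^*(\Gamma))$, the class $[e]$ is
not in its image.
\end{proof}

\end{document}
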